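\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remarks}[Theorem]{Remarks}
\def\C{\mathbb{C}}\def\P{\mathbb{P}}\def\cm{\mathfrak{m}}
\def\la{\lambda}\def\ga{\gamma}\def\Ga{\Gamma}\def\ep{\epsilon}\def\di{\partial}

\title[Degenerations with one or two vanishing cycles]{Degenerations of the transversal type $A_1$ with one or two vanishing cycles. The cubics of Severi and Cartan.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}\setcounter{tocdepth}{1}

\begin{abstract}
Let $f$ be a holomorphic germ whose critical locus $Z$ is equidimensional, of any dimension and codimension, and not necessarily a complete intersection. Assume that the transversal type is $A_1$ and degenerates only at the origin. We prove that the top Betti number $b$ of the Milnor fibre is positive, and we bound it below by polar invariants.

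We then classify the germs with $b\le2$, up to analytic equivalence and addition of squares. Exactly six have $b=1$: the pinch point, the triple point, and the secant cubics of the four Severi varieties. Those with $b=2$ are $x^3$, the squares of non-degenerate quadratic forms in at least two variables, and Cartan's four isoparametric cubics. Homogeneity is a conclusion and is not assumed.

As applications, we attach a discriminant cycle to every equidimensional singular locus of generic type $A_1$, list the homaloidal hypersurfaces with smooth singular scheme, and bound the jump of multiplicity by $b$.
\end{abstract}
\maketitle\tableofcontents

\section{Introduction}

\subsection{The setup}\label{Sec.Setup}
Let $f:(\C^N,o)\to(\C,0)$ be a non-zero holomorphic germ with $df(o)=0$. Write $X=V(f)$, let $J$ be the Jacobian ideal, and let $Z=V(J)\subset X$ be the critical locus. The function is \emph{Morse--Bott} at a point of $Z$ if it equals $y_1^2+\dots+y_c^2$ in suitable local coordinates. Equivalently, the scheme defined by $J$ is smooth there. At such points the transversal type is $A_1$.

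When $Z$ is a locally complete intersection, Kazarian, Kerner and N\'emethi \cite{KKN} record the degenerations of the transversal type by a Cartier divisor $\Delta^\bot\subset Z$ and compute its class. They ask for an extension to more general $Z$. However, for general $Z$ the type can degenerate in high codimension. The determinant of $3\times3$ matrices has a Gorenstein critical locus of dimension five, and is Morse--Bott at all its critical points but one. This raises two questions. How should such a degeneration be measured? And which degenerations are the simplest ones, playing the role of the classical pinch point?

By taking a transversal slice (see \S\ref{Sec.Cycle}), both questions reduce to the following situation.
\begin{enumerate}[i.]
\item The germ $f$ has an \emph{isolated degeneration}: it is Morse--Bott at every point of $Z\setminus\{o\}$, but not at $o$.
\item The codimensions of all the components of $Z$ have the same parity. This holds, for instance, if $Z$ is equidimensional.
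\end{enumerate}
By the splitting lemma, $f$ is the sum of a non-degenerate quadratic form and a germ in $\cm^3$, in disjoint variables. The second summand is non-zero and again satisfies i.\ and ii. Removing the squares only desuspends the Milnor fibre. We therefore state the results for $f\in\cm^3$, so that $N$ is the corank. \emph{Equivalent} will mean equal after a holomorphic change of coordinates.

\subsection{The number of vanishing cycles}
Let $F$ be the Milnor fibre of $f$ at $o$, and put
\[
b=b(f):=\dim \tilde H^{N-1}(F;\C).
\]
For an isolated critical point this is the Milnor number. Denote by $d$ the multiplicity of $f$, by $\ga$ the multiplicity of its generic polar curve, and by $\la$ its generic L\^e number $\la^0$. The last two are recalled in \S\ref{Sec.Polar}.

\begin{Theorem}\label{Thm.Bound}
Let $f\in\cm^3$ satisfy the assumptions of \S\ref{Sec.Setup}. Then $\ga\ge1$ and
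\[
b\ \ge\ \la-\ga\ \ge\ (d-2)\ga\ \ge\ 2\Big(\frac{d-2}{2}\Big)^N .
\]
In particular $b\ge1$.
\end{Theorem}

Thus every degeneration creates cohomology in the top degree, and $b$ can serve as its multiplicity.

\subsection{The classification}
Write $q_n=y_1^2+\dots+y_n^2$. For $a=1,2,4,8$, let $S_a$ be the determinant on the complexified space of Hermitian $3\times3$ matrices over the real division algebra of dimension $a$. These \emph{Severi cubics} have $3a+3$ variables. They are the symmetric determinant, the general determinant, the Pfaffian of skew $6\times6$ matrices, and the cubic invariant of $E_6$. Their singular loci are the four Severi varieties \cite{Zak},
\[
v_2(\P^2)\subset\P^5,\qquad \P^2\times\P^2\subset\P^8,\qquad Gr(2,6)\subset\P^{14},\qquad \mathbb{OP}^2\subset\P^{26}.
\]
Let $C_a$ be the restriction of $S_a$ to the matrices of trace zero. These are Cartan's isoparametric cubics \cite{Cartan}, in $5,8,14,26$ variables.

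\begin{Theorem}\label{Thm.Main}
Let $f\in\cm^3$ satisfy the assumptions of \S\ref{Sec.Setup}.
\begin{enumerate}[1.]
\item $b=1$ if and only if $f$ is equivalent to one of
\[
xy^2,\qquad x\,q_{2k}\ \ (k\ge1),\qquad S_1,\ S_2,\ S_4,\ S_8.
\]
\item $b=2$ if and only if $f$ is equivalent to one of
\[
x^3,\qquad q_N^2\ \ (N\ge2),\qquad C_1,\ C_2,\ C_4,\ C_8.
\]
\end{enumerate}
\end{Theorem}

\begin{Remarks}\
\begin{enumerate}[i.]
\item For $n\ge3$, the critical locus of $xq_n$ has components of codimensions $2$ and $n$. So for equidimensional $Z$ the first list has six members: the pinch point $xy^2$, the triple point $xq_2\sim xyz$, and the Severi cubics. In particular, a single vanishing cycle forces the corank to be at most $27$.
\item The parity assumption cannot be dropped from Theorem \ref{Thm.Bound}. For odd $n\ge3$ the germ $xq_n$ has an isolated degeneration with $b=0$, see \S\ref{Sec.Fibres}.
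\item For $q_N^2$ with $N\ge2$, all the inequalities of Theorem \ref{Thm.Bound} are equalities.
\item We do not classify the germs with $b\ge3$. For transversal types other than $A_1$ we obtain only inequalities, see Proposition \ref{Prop.Monodromy} and \S\ref{Sec.Jump}.
\end{enumerate}
\end{Remarks}

\subsection{The proof and the relation with the Legendre transform}
Theorem \ref{Thm.Bound} reduces the classification to the following statement, which needs no parity assumption.

\begin{Theorem}\label{Thm.Polar}
Let $f\in\cm^3$ have an isolated degeneration. Then $\la-\ga\le2$ if and only if $f$ is equivalent to a germ in the following table.
\[
\begin{array}{c|l}
(\ga,\la)&\text{germs}\\\hline
(1,2)&x^3,\quad x\,q_n\ (n\ge1),\quad S_a\\
(2,4)&x(x^2+q_n)\ (n\ge1),\quad C_a\\
(1,3)&q_N^2\ (N\ge1)
\end{array}
\]
\end{Theorem}

The argument, given in \S\ref{Sec.Proofs}, has three parts.
\begin{enumerate}[i.]
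\item Away from $o$, the monodromy $T$ acts on the sheaf of vanishing cycles by a scalar $\ep$. Hence the image of $T-\ep$ is supported at $o$. A count of characteristic cycles shows that its rank is at least $\la-\ga$.
\item If $\la=2\ga$, the blowup of $J$ gives the estimate $|x|\,|f|\le C|\nabla f|^2$. For $\ga\le2$ this leaves two possible shapes for the multiplicative Legendre transform of the cubic part of $f$. It is either a polynomial or of the form $A+Q^{3/2}$. The first case is covered by a theorem of Etingof--Kazhdan--Polishchuk and Chaput--Sabatino. We reduce the second case to the first by adding a variable.
\item The same estimate removes the terms of higher order. The remaining case $(\ga,\la)=(1,3)$ is treated by induction on hyperplane sections.
\end{enumerate}
The applications are collected in \S\ref{Sec.Applications}.

\subsection{History}
\begin{enumerate}[i.]
\item Siersma determined the Milnor fibre for transversal type $A_1$ when $Z$ is a smooth curve or a complete intersection curve \cite{Si1,Si2}. For smooth curves his formula already characterizes the pinch point by $b=1$. More general curves were considered by de Jong \cite{dJ}. Complete intersections of dimension two and three were treated in \cite{Zah,Ne,FM}. These works use deformations of $f$ to elementary singularities. No such deformation is used here.
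\item The polar invariants are due to L\^e, Teissier and Massey \cite{Le,Te,Ma1}. A different lower bound for the top Betti number is given in \cite{Ma2}. The result closest to Theorem \ref{Thm.Polar} is in Massey's recent note \cite{Ma3}. It shows that $\la=1$ characterizes Morse points, and that $\la\in\{2,3\}$ forces a smooth polar curve and multiplicity at most four after the squares are removed. It gives no normal forms in these two cases.
\item The Severi varieties were classified by Zak \cite{Zak}. Their characterizations by Cremona transformations \cite{ES} and by the Legendre transform \cite{EKP,CS} start from homogeneous data. The passage from a solution of Cartan's eiconal equation to a Jordan norm, which appears in Step 3 of \S\ref{Sec.Cubic}, is known from the work of Tkachev \cite{Tk}. We include the short computation.
\end{enumerate}

\section{Preparations}

\subsection{Some cubic forms}\label{Sec.Forms}
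We call $x^3$, $xq_n$ ($n\ge1$) and $S_a$ the \emph{Jordan cubics}. The following properties of a Jordan cubic $G$ are classical, see \cite{Zak} and \cite[\S3]{EKP}.
\begin{enumerate}[i.]
\item The polar map $[x]\mapsto[\nabla G(x)]$ is birational.
\item The linear maps preserving $G$ up to a scalar act transitively on $\{G\ne0\}$. Hence the hyperplanes $\ker dG(e)$ with $G(e)\ne0$ form a dense orbit. We call the restriction of $G$ to such a hyperplane its \emph{general section}. The general section of $S_a$ is $C_a$, and that of $xq_{n+1}$ is $x(x^2+q_n)$.
\item The partial derivatives of $S_a$ generate the homogeneous ideal of the Severi variety. This variety is smooth and arithmetically Cohen--Macaulay.
\end{enumerate}
We use the following classification. It is stated in \cite[Theorem 3.10]{EKP}, and a complete proof is given in \cite[Corollary 4]{CS}.

\begin{Theorem}\label{Thm.EKP}
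Let $G$ be a cubic form whose Hessian determinant is not identically zero. Suppose that $G_*(\nabla G)=G^2$ for some cubic form $G_*$ on the dual space. Then $G$ is linearly equivalent to a Jordan cubic.
\end{Theorem}

\begin{Lemma}\label{Lem.Ideal}
Let $P$ be one of the cubics listed in Theorem \ref{Thm.Polar}. Every form of degree at least three that vanishes on the critical set of $P$ lies in the Jacobian ideal $J(P)$.
\end{Lemma}
\begin{proof}
This is clear for $x^3$ and $xy^2$. For $S_a$ the ideal $J(P)$ is radical by iii. For $xq_n$ with $n\ge2$ it equals $(x,q_n)\cap(y_1,\dots,y_n)$, which is radical.

For $x(x^2+q_n)$ we have $J(P)=(3x^2+q_n,xy_1,\dots,xy_n)\supset x\cm^2+q_n\cm$. If $n\ge2$, the ideal of the critical set is $(x,q_n)$. If $n=1$, then $x\cm^2+q_n\cm=\cm^3$. The claim follows in both cases.

For $C_a$, write the adjugate of a traceless matrix $x$ as $\kappa\cdot1+w$, with $w$ traceless. The entries of $w$ generate $J(P)$. The ideal $J(P)+(\kappa)$ defines a general hyperplane section of the cone over the Severi variety, so it is radical by iii. The Jordan product of $x$ with its adjugate is $P(x)\cdot1$. Hence $\kappa x=P(x)\cdot 1-x\circ w$, and so $\kappa\cm\subset J(P)$. Thus $J(P)$ and $J(P)+(\kappa)$ agree in degrees at least three.
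\end{proof}

\subsection{The polar curve and the blowup of the Jacobian ideal}\label{Sec.Polar}
In this subsection and the next, $f\in\cm^2$ is any non-zero germ, represented on a small ball $U$. We regard $\nabla f$ as a map to the dual space.

\subsubsection{The central divisors}
Let $\pi:B\to U$ be the normalized blowup of $J$, and let $\sigma:B\to\P^{N-1}$ be the extension of $[\nabla f]$. The map $(\pi,\sigma)$ is finite. Each component $E$ of the divisor of $J\mathcal O_B$ defines a valuation $v_E$. Since $B$ is normal and $\pi$ is proper, for every germ $h$ and every integer $r\ge1$ we have
\begin{equation}\label{Eq.Valuative}
v_E(h)\ge r\,v_E(J)\ \text{ for all }E\quad\Longrightarrow\quad |h|\le C|\nabla f|^r\ \text{ near }o.
\end{equation}
Call $E$ \emph{central} if $\pi(E)=\{o\}$. If $f$ has an isolated degeneration, then over $U\setminus\{o\}$ we are blowing up a smooth centre. Therefore
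\begin{equation}\label{Eq.Noncentral}
v_E(J)=1,\qquad v_E(f)=2\qquad\text{for every non-central }E.
\end{equation}

A central divisor $E$ is mapped finitely onto $\P^{N-1}$, with some degree $\delta_E$. Put $m=v_E(\cm)$ and $e=v_E(J)$. Near a general point of $E$ there are coordinates $(t,p)$ with $E=\{t=0\}$ and $\nabla f=t^ep$, where $p$ runs over an open subset of an affine chart of $\P^{N-1}$. By rescaling $t$ we may let $p$ run over an open subset $\Omega$ of the dual space. We obtain a holomorphic map
\begin{equation}\label{Eq.Chart}
x(t,p)=\sum_{k\ge m}t^kx_k(p),\qquad x_m\not\equiv0,\qquad \nabla f(x(t,p))=t^ep .
\end{equation}
Integration in $t$ gives $f(x(t,p))=\frac{m}{e+m}\langle p,x_m\rangle t^{e+m}+\cdots$. On the other hand, the differential of this function in $p$ is $\langle p,dx_m\rangle t^{e+m}+\cdots$. If $\langle p,x_m\rangle$ vanished identically, then so would $\langle p,dx_m\rangle$, and hence also $\langle dp,x_m\rangle$. This is impossible, so
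\begin{equation}\label{Eq.Teissier}
\langle p,x_m\rangle\not\equiv0,\qquad v_E(f)=v_E(J)+v_E(\cm).
\end{equation}

\subsubsection{The numbers $\ga$ and $\la$}
For a generic linear form $\ell$, the polar curve $\Ga$ is the closure of $\{x\notin Z:\nabla f(x)\in\C\ell\}$. The fibre $\sigma^{-1}[\ell]$ meets $\pi^{-1}(o)$ only at general points of central divisors. So $\Ga$ is reduced, and its branches are the arcs $t\mapsto x(t,\ell)$. It also follows that $[\ell]$ is not a limit of $[\nabla f]$ at any point of $Z\setminus\{o\}$ near $o$. Set
\[
\ga=\sum_{E\text{ central}}\delta_E\,v_E(\cm),\qquad \la=\sum_{E\text{ central}}\delta_E\,v_E(J).
\]
Take $\ell$ as the first coordinate. By \eqref{Eq.Teissier} and the inclusion $J\subset\cm^{d-1}$,
\begin{equation}\label{Eq.Numbers}
\ga=\Ga\cdot V(\ell),\qquad \la=\Ga\cdot V(\di_1f),\qquad \la+\ga=\Ga\cdot V(f),\qquad \la\ge(d-1)\ga.
\end{equation}
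If $f$ is homogeneous, then $\Ga$ is a union of lines, $\ga$ is the degree of the polar map, and $\la=(d-1)\ga$.

\begin{Lemma}\label{Lem.Nonempty}
If $f\in\cm^3$ has an isolated degeneration, then $\ga\ge1$.
\end{Lemma}
\begin{proof}
Otherwise there is no central divisor, and \eqref{Eq.Valuative} and \eqref{Eq.Noncentral} give $|f|\le C|\nabla f|^2$. On a generic line this implies $d\ge2(d-1)$, contrary to $d\ge3$.
\end{proof}

\subsubsection{The cubic part}\label{Sec.Initial}
Suppose that $d=3$ and that the cubic part $P$ of $f$ has non-zero Hessian determinant. For generic $\ell$, the solutions of $\nabla P(y)=\ell$ are non-degenerate. Each of them extends uniquely to a solution $y(\tau)$ of $\tau^{-2}\nabla f(\tau y)=\ell$. Then $\tau\mapsto\tau y(\tau)$ is a smooth branch of $\Ga$ on which $J$ has order two. Two solutions give the same branch exactly when they are equal up to sign. So the number of these branches is the degree of the polar map of $P$.

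\subsection{Vanishing cycles}\label{Sec.Sheaves}
We use complex coefficients; a general reference is \cite{Di}. Let $\psi$ and $\phi$ be the perverse sheaves of nearby and vanishing cycles of $\C_U[N]$ along $f$, with monodromy $T$. There is a $T$-equivariant exact sequence
\[
0\to\C_X[N-1]\to\psi\to\phi\to0,
\]
and $\mathcal H^0(\phi)_o=\tilde H^{N-1}(F)$.

For a perverse sheaf $K$, let $m(K)$ be the multiplicity of $T^*_oU$ in its characteristic cycle. This number is non-negative and additive in exact sequences. It depends linearly on the function $x\mapsto\chi(K_x)$. For a sheaf supported at $o$ it is the rank. Finally,
\begin{equation}\label{Eq.CC}
m(\C_U[N])=0,\qquad m(\C_X[N-1])=\ga,\qquad m(\phi)=\la,
\end{equation}
see \cite{BMM}, \cite[Theorem 2.3]{PP} or \cite{Ma1}.

\section{The proofs}\label{Sec.Proofs}

\subsection{The lower bound}
The first statement holds for any transversal type.

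\begin{Proposition}\label{Prop.Monodromy}
Let $0\ne f\in\cm^2$, and let $R(T)=\prod_{i=1}^r(T-\ep_i)$ with $\ep_i\in\C^*$. If $R(T)$ acts by zero on $\phi|_{U\setminus\{o\}}$, then $b\ge\la-r\ga$.
\end{Proposition}
\begin{proof}
Denote by $i:X\to U$ and $j:U\setminus X\to U$ the inclusions, and fix $\ep\in\C^*$. For a suitable local system $L$ of rank one, pulled back from the punctured disc by $f$, there is the Wang triangle
\[
\psi\xrightarrow{\ T-\ep\ }\psi\longrightarrow i^*Rj_*L[N]\xrightarrow{\ +1\ }.
\]
Since $X$ is a hypersurface, $j_!L[N]$ and $Rj_*L[N]$ are perverse. Hence
\[
\operatorname{coker}(T-\ep\,|\,\psi)={}^pH^0(i^*Rj_*L[N])=\operatorname{coker}\big(j_!L[N]\to Rj_*L[N]\big).
\]
By the triangle, the stalks of $Rj_*L[N]$ on $X$ have Euler characteristic zero. So this complex has the same stalk Euler characteristics as $\C_U[N]\oplus\C_X[N-1]$, and \eqref{Eq.CC} gives $m(Rj_*L[N])=\ga$. As $\phi$ is a quotient of $\psi$, we get
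\[
m\big(\operatorname{coker}(T-\ep\,|\,\phi)\big)\le\ga .
\]
The cokernel of $R(T)$ on $\phi$ is filtered by quotients of the cokernels of the maps $T-\ep_i$. Therefore the image $K$ of $R(T)$ satisfies $m(K)\ge\la-r\ga$. By assumption $K$ is supported at $o$. The surjection of perverse sheaves $\phi\to K$ is surjective on $\mathcal H^0$, so $b\ge\dim K_o=m(K)$.
\end{proof}

\begin{Lemma}\label{Lem.Section}
Let $f\in\cm^3$ have an isolated degeneration, with $N\ge2$. Its restriction $f_H$ to a generic hyperplane $H\ni o$ has multiplicity $d$ and an isolated degeneration. The invariants of $f_H$ satisfy
\[
\la_H-\ga_H\le2\ga .
\]
\end{Lemma}
\begin{proof}
Choose linear coordinates $z_1,\dots,z_N$ such that $z_1$ is generic for $f$, $H=V(z_1)$, and $z_2$ is generic for $f_H$. The hyperplane $H$ is transversal to $Z\setminus\{o\}$ and meets $\Ga$ only at $o$. This gives the first assertion.

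Let $\Pi$ be the closure of $V(\di_3f,\dots,\di_Nf)\setminus Z$, regarded as a cycle. At a point of $\Pi\cap Z\setminus\{o\}$, some non-zero combination of $dz_1$ and $dz_2$ is a limit direction of $df$, hence is conormal to $Z$. By the choice of $z_1$ and $z_2$, no such point lies on $H$. Thus $\Pi$ is a surface, and $\Pi\cdot H$ is the polar curve of $f_H$.

Write $\Pi\cdot V(\di_2f)=\Ga+\Lambda$, with $\Lambda$ supported on $Z$. Intersecting with $H$ gives
\[
\la_H=\ga+\Lambda\cdot H .
\]
Near a point of $\Lambda\setminus\{o\}$ we have $|\di_1f|\le C|\di_2f|$ on $\Pi$, because $[dz_1]$ is not a limit of $[df]$. There we also have $|f|\le C|\nabla f|^2$, because $f$ is Morse--Bott. Hence $\Pi\cdot V(f)\ge2\Lambda$. Intersecting with $H$ again,
\[
\la_H+\ga_H\ge2\,\Lambda\cdot H=2(\la_H-\ga).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.Bound}]
At a Morse--Bott point where $Z$ has codimension $c$, the sheaf $\phi$ is a shifted local system of rank one, and $T=(-1)^c$. By the parity assumption this sign is constant on $Z\setminus\{o\}$. So Proposition \ref{Prop.Monodromy} applies with $r=1$. Together with \eqref{Eq.Numbers} it gives $b\ge\la-\ga\ge(d-2)\ga$. Lemma \ref{Lem.Nonempty} gives $\ga\ge1$.

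By Lemma \ref{Lem.Section} and \eqref{Eq.Numbers} we have $(d-2)\ga_H\le2\ga$. For a germ in one variable $\ga=1$. Induction on $N$ now gives $\ga\ge\big(\frac{d-2}2\big)^{N-1}$.
\end{proof}

\subsection{The cases $(\ga,\la)=(1,2)$ and $(2,4)$}\label{Sec.Cubic}
Let $f\in\cm^3$ have an isolated degeneration, with $\la-\ga\le2$. Since $\la\ge2\ga\ge2$, the pair $(\ga,\la)$ is $(1,2)$, $(2,4)$ or $(1,3)$.

\begin{Proposition}\label{Prop.Cubic}
If $\la=2\ga$, then near $o$
\begin{equation}\label{Eq.Key}
|x|\,|f(x)|\le C\,|\nabla f(x)|^2 .
\end{equation}
If moreover $\ga=1$, then $f$ is equivalent to a Jordan cubic. If $\ga=2$, then $f$ is equivalent to some $C_a$ or to $x(x^2+q_n)$ with $n\ge1$.
\end{Proposition}
\begin{proof}
{\bf Step 1.} Every central divisor satisfies $v_E(J)\ge(d-1)v_E(\cm)\ge2v_E(\cm)$. The assumption $\la=2\ga$ forces equality. Hence $d=3$, and $v_E(f)=3v_E(\cm)$ by \eqref{Eq.Teissier}. So $v_E(\cm f)=2v_E(J)$ for central $E$. By \eqref{Eq.Noncentral} the same holds for the other divisors, and \eqref{Eq.Key} follows from \eqref{Eq.Valuative}.

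Let $P$ be the cubic part of $f$. In \eqref{Eq.Chart} we now have $e=2m$, hence $\nabla P(x_m(p))=p$. Thus $P$ has non-zero Hessian determinant. Putting $\tau=t^m$, we see that every branch of $\Ga$ is one of those constructed in \S\ref{Sec.Initial}. Therefore the polar map of $P$ has degree $\ga$.

Put $\xi=\nabla P(x)$. The field of even rational functions of $x$ has degree $\ga$ over $\C(\xi)$. Regard its element $P(x)^2$ as an algebraic function $g(\xi)$, homogeneous of degree three. This is the multiplicative Legendre transform of $P$. Differentiate the identity $g(\nabla P)=P^2$, and use $P''(x)x=2\nabla P(x)$. As $P''(x)$ is generically invertible, this gives
\begin{equation}\label{Eq.Legendre}
\nabla g(\xi)=P(x)\,x,\qquad\text{and hence}\qquad \nabla P\big(\nabla g(\xi)\big)=g(\xi)\,\xi .
\end{equation}
Replace $x$ by $\tau x$ in \eqref{Eq.Key} and let $\tau\to0$. We get $|x|\,|P(x)|\le C|\nabla P(x)|^2$. By \eqref{Eq.Legendre} and Euler's formula, all the branches of $g$ satisfy
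\begin{equation}\label{Eq.Bounded}
|\nabla g(\xi)|\le C|\xi|^2,\qquad |g(\xi)|\le C|\xi|^3 .
\end{equation}
If $\ga=1$, then $g$ is rational and locally bounded, so it is a cubic form. By Theorem \ref{Thm.EKP}, $P$ is a Jordan cubic.

\smallskip
{\bf Step 2.} Let $\ga=2$. Then $g$ is not rational, since otherwise \eqref{Eq.Legendre} would give a rational inverse of the polar map. By \eqref{Eq.Bounded}, the symmetric functions of its two branches are polynomials. So $g=A+\sqrt D$, where $A$ is a cubic form and $D$ is a sextic form that is not a square.

The gradient of $\sqrt D$ is locally bounded, so $D$ has no factor of multiplicity one. Let $Q$ be the product of the irreducible factors that occur in $D$ with odd multiplicity. Its degree is positive and even, and $Q^3$ divides $D$. Hence $Q$ is a quadratic form, and after rescaling it
\[
g=A+s^3,\qquad s^2=Q,\qquad s\notin\C(\xi).
\]
Put $w=\nabla A(\xi)$ and $y=L\xi:=\frac32\nabla Q(\xi)$. Here $L$ is a symmetric linear map, and
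\[
\nabla g=w+sy,\qquad \langle\xi,w\rangle=3A,\qquad\langle\xi,y\rangle=3Q.
\]
The second identity of \eqref{Eq.Legendre} splits into its even and odd parts in $s$:
\begin{equation}\label{Eq.Split}
\nabla P(w)+Q\,\nabla P(y)=A\,\xi,\qquad P''(y)\,w=Q\,\xi .
\end{equation}
The second equation gives $\langle\nabla P(w),y\rangle=\frac12\langle P''(y)w,w\rangle=\frac32QA$. Pairing the first equation with $y$, we obtain $\frac32QA+3Q\,P(y)=3QA$. Thus
\[
A(\xi)=2P(L\xi),\qquad w=2L\nabla P(y).
\]
In particular $\nabla g=P(x)x$ always lies in the image of $L$. So $L$ is invertible.

\smallskip
{\bf Step 3.} Equip $\C^N$ with the non-degenerate quadratic form $q(y)=\langle L^{-1}y,y\rangle=3Q$. Let $y^\#=L\nabla P(y)$ be the gradient of $P$ with respect to this form, and put $y\times z=LP''(y)z$. Since $w=2y^\#$, the equations \eqref{Eq.Split} become the first two of
\[
(y^\#)^\#=\tfrac12P\,y-\tfrac1{12}q\,y^\#,\qquad y\times y^\#=\tfrac16q\,y,\qquad q(y^\#)=\tfrac1{12}q^2 .
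\]
Here $P$ and $q$ are evaluated at $y$. The third identity is the eiconal equation. It follows by pairing the second with $y$.

On $\C\oplus\C^N$, with the quadratic form $6u^2+q(y)$, consider the cubic
\[
G(u,y)=2u^3-\tfrac12u\,q(y)+P(y).
\]
Its gradient map is $\Phi(u,y)=(u',y')=\big(u^2-\frac1{12}q,\ y^\#-uy\big)$. The three identities give
\begin{align*}
(u')^2-\tfrac1{12}q(y')&=\big(u^2-\tfrac1{12}q\big)^2-\tfrac1{12}\big(\tfrac1{12}q^2-6uP+u^2q\big)=\tfrac12G\,u,\\
(y')^\#-u'y'&=\big(\tfrac12P-\tfrac16uq\big)y+u'y^\#-u'(y^\#-uy)=\tfrac12G\,y .
\end{align*}
So $\Phi(\Phi(u,y))=\frac12G(u,y)\cdot(u,y)$. In particular $\Phi$ is dominant. Pairing this equality with $\Phi(u,y)$ gives $G\circ\Phi=\frac12G^2$. By Theorem \ref{Thm.EKP}, $G$ is a Jordan cubic.

We have $G(1,0)\ne0$ and $\ker dG(1,0)=\{u=0\}$. Hence $P$ is the general section of $G$. Since $\ga=2$, we have $N\ge2$. So $P$ is equivalent to some $C_a$ or to $x(x^2+q_n)$ with $n\ge1$.

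\smallskip
{\bf Step 4.} It remains to show, in both cases, that $f$ is equivalent to $P$. Write $f=P+h+\cdots$, where $h$ is a form of degree $k\ge4$ and the dots have higher order. Suppose that $\nabla P(z)=0$ and $h(z)\ne0$. On the line $x=tz$, the left side of \eqref{Eq.Key} has order $k+1$. The right side has order at least $2k-2>k+1$, a contradiction.

So $h$ vanishes on the critical set of $P$. By Lemma \ref{Lem.Ideal}, $h=\sum h_i\di_iP$ with forms $h_i$ of degree $k-2$. The substitution $x_i\mapsto x_i-h_i$ removes $h$, and \eqref{Eq.Key} is preserved up to the constant. Repeating this step, we get a formal change of coordinates that takes $f$ to $P$. By Artin's approximation theorem \cite{Ar}, there is a convergent one.
\end{proof}

\subsection{The case $(\ga,\la)=(1,3)$}

\begin{Proposition}\label{Prop.Quartic}
If $f\in\cm^3$ has an isolated degeneration with $(\ga,\la)=(1,3)$, then $f$ is equivalent to $q_N^2$.
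\end{Proposition}
\begin{proof}
We use induction on $N$. For $N=1$ we have $d=\la+1=4$. Let $N\ge2$. By \eqref{Eq.Numbers}, $d$ is $3$ or $4$.

\smallskip
{\bf Step 1.} We show that $(\ga_H,\la_H)=(1,3)$ for some hyperplane $H$ as in Lemma \ref{Lem.Section}. Since $\la_H-\ga_H\le2$, it is enough to exclude $\la_H=2\ga_H$. For $d=4$ this follows from \eqref{Eq.Numbers}. Suppose that $d=3$, and let $P$ be the cubic part of $f$.

There is a single central divisor, with $m=1$ and $e=3$. After shrinking $\Omega$, the function $f(x(t,p))$ has order four in $t$ for every $p\in\Omega$. The coefficient of $t^2$ in $\nabla f(x(t,p))=t^3p$ gives $\nabla P(x_1)=0$. Differentiating in $p$, we obtain
\[
\big(tP''(x_1)+t^2M+\cdots\big)\big(t\,Dx_1+t^2Dx_2+\cdots\big)=t^3\,\mathrm{Id}
\]
for some matrix $M$. Hence $P''(x_1)Dx_2+M\,Dx_1=\mathrm{Id}$, and so
\[
\operatorname{rank}P''(x_1)+\operatorname{rank}Dx_1\ge N .
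\]

Suppose that $Dx_1$ has rank at most one at some $p$. Then $P''(x_1)$ has rank $N-1$. In suitable linear coordinates $P=z\,q_{N-1}(y)+c(y)$, with $c$ a cubic form. The coefficient of $z^{N-2}$ in the Hessian determinant of $P$ is a non-zero multiple of $q_{N-1}$. By \S\ref{Sec.Initial}, $J$ has order two on a branch of $\Ga$. But $\Ga$ has only one branch, on which this order is three.

So $Dx_1$ has rank at least two. Choose $p_0\in\Omega$ and a hyperplane that contains $x_1(p_0)$ but not the image of $Dx_1(p_0)$. Let $H$ be a generic hyperplane close to it. By the implicit function theorem there is a holomorphic arc $p(t)$ in $\Omega$ with $x(t,p(t))\in H$. Along the resulting arc in $H$, the product $|x|\,|f_H|$ has order five, while $|\nabla f_H|^2$ has order at least six. Thus $f_H$ violates \eqref{Eq.Key}, and $\la_H\ne2\ga_H$.

\smallskip
{\bf Step 2.} By induction $f_H$ is equivalent to $q_{N-1}^2$. In particular $d=4$. As $f$ is Morse--Bott away from $o$, its irreducible factors have multiplicity at most two. Write $f=h^2u$, with $hu$ reduced. Then $V(h)\cap V(u)\subset\{o\}$, and $V(h)$ is smooth away from $o$.

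We claim that $u$ is a unit. If $N\ge3$, then $Z\cap H$ is a hypersurface of positive dimension in $H$. So $Z$ contains a hypersurface, and $h$ is not a unit. The inclusion $V(h)\cap V(u)\subset\{o\}$ then forces $u$ to be a unit. If $N=2$, the polar curve is $V(\di_2f/h)$. So $1=\ga=3-\operatorname{mult}h$, and again $u$ is a unit.

We may therefore assume that $f=h^2$, where $h$ has an isolated critical point. The germs $f$ and $h$ have the same polar curve. By \eqref{Eq.Numbers}, $\Ga\cdot V(h)=\frac12(\la+\ga)=2$. Applying \eqref{Eq.Numbers} to $h$, we find that its Milnor number is $\Ga\cdot V(\di_1h)=2-\ga=1$. So $h$ is equivalent to $q_N$.
\end{proof}

\subsection{The Milnor fibres of the models, and the end of the proofs}\label{Sec.Fibres}
Every germ in the table of Theorem \ref{Thm.Polar} has an isolated degeneration. For the Jordan cubics and for $q_N^2$ this is seen from the Jacobian ideal. For the general sections it follows from Lemma \ref{Lem.Section}. We compute $b$ in each case.
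\begin{enumerate}[i.]
\item We have $b(x^3)=2$ and $b(q_1^2)=3$. For $N\ge2$, the Milnor fibre of $q_N^2$ is homotopy equivalent to two disjoint spheres $S^{N-1}$, so $b=2$.
\item The Milnor fibre of $xq_n$ is $\{q_n\ne0\}\subset\C^n$. For $n=1$ this is $\C^*$, so $b=1$. For $n\ge2$ it is homotopy equivalent to the mapping torus of the antipodal map of $S^{n-1}$. If $n$ is even, then $b=1$ and $H^{n-1}\ne0$. If $n\ge3$ is odd, then $b=0$.
\item The Milnor fibres of the cubics $S_a$ are the homogeneous spaces
\[
SL_3/SO_3,\qquad SL_3,\qquad SL_6/Sp_6,\qquad E_6/F_4 .
\]
Each retracts onto its compact form, a simply connected closed manifold of dimension $3a+2$. Hence $b=1$ and $H^{3a+1}=0$.
\item Let $P$ be the general section of a Jordan cubic $G$ in $N+1\ge3$ variables. By L\^e's attaching theorem \cite{Le}, the Milnor fibre $F_G$ is obtained up to homotopy from $F_P$ by attaching $\Ga\cdot V(G)=3$ cells of dimension $N$. Therefore
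\[
b(P)=3-b(G)+\dim H^{N-1}(F_G).
\]
By iii.\ this gives $b(C_a)=2$. By ii.\ it gives $b\big(x(x^2+q_n)\big)\ge3$ for all $n\ge1$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{Thm.Polar}]
Propositions \ref{Prop.Cubic} and \ref{Prop.Quartic} give one implication. Conversely, the Jordan cubics and $q_N^2$ have birational polar maps, which gives their invariants. A general section has $\la=2\ga$, and $\ga\le2$ by Lemma \ref{Lem.Section}. The sections in the table have $N\ge2$ and $b\ge2$, so they are not Jordan cubics. By Proposition \ref{Prop.Cubic} they have $\ga=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.Main}]
If $b\le2$, then $\la-\ga\le2$ by Theorem \ref{Thm.Bound}. So $f$ is equivalent to a germ in the table of Theorem \ref{Thm.Polar}. The values of $b$ found in i.--iv.\ select exactly the two stated lists.
\end{proof}

\section{Applications}\label{Sec.Applications}

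\subsection{The discriminant cycle}\label{Sec.Cycle}
Let $X=V(f)$ be a hypersurface in a complex manifold of dimension $N$, where $f$ denotes a local equation. Assume that its singular locus $Z$ has pure codimension $c$ and that the generic transversal type is $A_1$. Let $D\subset Z$ be the analytic subset where $f$ is not Morse--Bott, with irreducible components $D_i$. Let $F_i$ be the Milnor fibre at a general point of $D_i$, and set
\[
\Delta=\sum_i b_i\,[D_i],\qquad b_i=\dim\tilde H^{N-\dim D_i-1}(F_i).
\]
On the smooth part of $Z$, the set $D$ is the support of the divisor $\Delta^\bot$ of \cite{KKN}. The multiplicities of $\Delta$ and $\Delta^\bot$ differ in general.

\begin{Corollary}
All the coefficients $b_i$ are positive. If $b_i\le2$, then the slice of $f$ transversal to $D_i$ at a general point is, up to squares, a germ from Theorem \ref{Thm.Main}. In particular, a component with $b_i=1$ has codimension $1,3,5,9$ or $17$ in $Z$. In codimension one its general point is a pinch point or a triple point.
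\end{Corollary}
\begin{proof}
Take a Whitney stratification compatible with $X$, $Z$ and $D$. Let $S$ be a normal slice to the open stratum of $D_i$. It is transversal to all nearby strata. So $f|_S$ has critical locus $Z\cap S$, of pure codimension $c$, and is Morse--Bott away from the base point. Its Milnor fibre has the cohomology of $F_i$.

Suppose that $f|_S$ were Morse--Bott at the base point too. Then the Hessian of $f$ would have rank at least $c$ there. The critical scheme of $f$ would lie in a smooth germ of codimension $c$, hence would equal that germ. This contradicts the definition of $D$.

So Theorems \ref{Thm.Bound} and \ref{Thm.Main} apply to $f|_S$ after the squares are removed. The critical loci of $xy^2$ and $xyz$ are curves, and that of $S_a$ has dimension $2a+1$.
\end{proof}

\subsection{Projective hypersurfaces with smooth singular scheme}
Let $X\subset\P^n$, $n\ge1$, be defined by a form $f$ of degree $d\ge3$, possibly non-reduced. Denote by $\operatorname{pol}(X)$ the degree of its polar map. The hypersurface is called \emph{homaloidal} if this degree is one. Homaloidal hypersurfaces with isolated singularities were classified by Huh \cite{Huh}.

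\begin{Corollary}
Suppose that the singular scheme of $X$ is smooth. It may be empty or disconnected.
\begin{enumerate}[1.]
\item $\operatorname{pol}(X)\ge\big(\frac{d-2}2\big)^n$.
\item $X$ is homaloidal if and only if $f$ is a Jordan cubic or the square of a non-degenerate quadratic form.
\item If $d=3$, then $\operatorname{pol}(X)=2$ if and only if $f$ is linearly equivalent to $x(x^2+q_n)$ or to some $C_a$.
\end{enumerate}
\end{Corollary}
\begin{proof}
The germ of $f$ at the origin has an isolated degeneration, with $\ga=\operatorname{pol}(X)$ and $\la=(d-1)\ga$. Part 1 was obtained in the proof of Theorem \ref{Thm.Bound}, without using parity. It shows that a homaloidal $X$ has $d\le4$. Equivalent homogeneous germs are linearly equivalent, so parts 2 and 3 follow from Theorem \ref{Thm.Polar}.
\end{proof}

\subsection{The jump of multiplicity}\label{Sec.Jump}
In \cite{KKN} the jumps of multiplicity along a smooth projective curve $Z$ are bounded by global degrees. Proposition \ref{Prop.Monodromy} gives a local bound for ordinary transversal types of any multiplicity. It imposes no condition on $Z$ at the point of degeneration.

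\begin{Corollary}
Let $0\ne f\in\cm^2$ and $p\ge2$. Suppose that $Z\setminus\{o\}$ is smooth, and that at each of its points the transversal type is an ordinary $p$-fold point. Then
\[
\operatorname{mult}_of\le p+1+b(f).
\]
\end{Corollary}
\begin{proof}
Along $Z\setminus\{o\}$, the ideal $J$ has the same integral closure as $I_Z^{p-1}$. So the non-central divisors have $v_E(J)=p-1$ and $v_E(f)=p$. If $\ga=0$, then \eqref{Eq.Valuative} gives $|f|^{p-1}\le C|\nabla f|^p$. Hence $d(p-1)\ge p(d-1)$, that is, $d\le p$.

Let $\ga\ge1$. Along $Z\setminus\{o\}$ the sheaf $\phi$ is a shifted local system on which $T^p=1$. By Proposition \ref{Prop.Monodromy} and \eqref{Eq.Numbers}, $b\ge\la-p\ga\ge(d-1-p)\ga$. The bound follows.
\end{proof}

\end{document}
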